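\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{A Plancherel formula and an inverse theorem for the bead model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the bead model in a square integrable environment which varies both along and across the strings. We show that its free energy is that of the homogeneous model plus the Green potential of a positive measure on the upper half-plane. For periodic environments, and for ergodic random ones, the first moment of this measure is a fixed multiple of the variance of the environment. In the periodic case the measure records the areas $m_{k,\ell}$ of infinitely many smooth phases, and $\sum k\,m_{k,\ell}$ is half the variance. We then solve the inverse problem: every nonnegative array for which this sum is finite occurs, and it determines all the weighted volumes of bead configurations on the torus. As an application, among all periodic or ergodic environments of a given variance, the surface tension at a rational tilt is minimised by a periodic environment with a single smooth phase.
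\end{abstract}

\maketitle

\section{Introduction and overview}

\subsection{Bead configurations in an environment}
Fix $n\ge2$, and let $\mathbb{T}_n:=[0,1)\times\Z_n$ be a union of $n$ circular strings. A \textbf{bead configuration} places the same number $k$ of points on every string, so that the points on neighbouring strings interlace. Reading the first coordinate as time, we may regard a bead at $(t,h)$ as the jump of a walker from site $h$ to site $h+1$. Interlacing says that the walkers never collide. The sets $X_t\subseteq\Z_n$ of occupied sites form the \textbf{occupation process}, and their common size $\ell$ is the \textbf{occupation number}.

Johnston \cite{J} developed a continuous Kasteleyn theory for this model and computed the volume of the set of configurations with given $(n,k,\ell)$. He deduced that at unit density and \textbf{tilt} $\tau=\ell/n$, the free energy per bead tends to
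\begin{equation}\label{eq:J}
1+\log\sin(\pi\tau)-\log\pi ,
\end{equation}
as predicted by Shlyakhtenko and Tao \cite{ST}. The computation diagonalises the Kasteleyn operator in the Fourier basis, and so relies on translation invariance.

Discrete Kasteleyn theory goes much further. Kenyon, Okounkov and Sheffield \cite{KOS} found the phase diagram of every periodic bipartite dimer model, and Kenyon and Okounkov \cite{KO} determined which phase diagrams occur. We have two goals in this article. The first is to obtain such a theory for the bead model, where the space of environments has infinite dimension. The second is to obtain an exact statement which survives when the environment is random and no longer periodic.

An \textbf{environment} is a real function $V=(V_h(t))$ on $\mathbb{T}_n$. It gives an occupation process the weight
\begin{equation}\label{eq:weight}
\exp\Big\{\int_0^1\sum_{h\in X_t}V_h(t)\,\dd t\Big\}.
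\end{equation}
We work in the Hilbert space
\[
\mathcal V_n:=\Big\{V\in L^2(\mathbb{T}_n):\ \sum_hV_h(t)=0\text{ for a.e. }t,\quad \int_0^1V_h(t)\,\dd t=0\text{ for all }h\Big\},
\]
and call $v(V):=\frac1n\sum_h\int_0^1V_h^2\,\dd t$ the \textbf{variance} of $V$. If $B_h'=V_h$, then \eqref{eq:weight} is the product over the beads $(t,h)$ of the intensities $a_h(t):=e^{B_h(t)-B_{h+1}(t)}$. Conversely, any positive periodic intensities with $\log a_h\in H^1$ take this form after a change of time and multiplication by a constant. In this sense the two constraints in $\mathcal V_n$ are only a normalisation.

\subsection{Partition functions and the free energy}
Let $\mathrm{Vol}_{k,\ell}(V)$ be the integral of \eqref{eq:weight} over the configurations with $k$ beads per string and occupation number $\ell$, with $\mathrm{Vol}_{0,\ell}(V):=\binom n\ell$. Now extend $V$ periodically to a torus with $pn$ strings of length $p'$. Let $Z_{p,p'}(T,\ell)$ be the total weight of configurations on this torus with $\ell$ walkers, when each bead carries a further factor $T>0$. We combine $T$ and the tilt into one point
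\[
\zeta=Te^{\iota\pi\tau}
\]
of the upper half-plane $\HH$, and define the \textbf{free energy} and the \textbf{surface tension} by
\begin{equation}\label{eq:fdef}
f_V(\zeta):=\lim_{p\to\infty}\lim_{p'\to\infty}\frac{\log Z_{p,p'}(T,\lfloor\tau pn\rfloor)}{pn\,p'},
\qquad
\sigma_V(\rho,\tau):=\sup_{T>0}\big\{\rho\log T-f_V(Te^{\iota\pi\tau})\big\}.
\end{equation}
The \textbf{bead density} is $\rho_V(\zeta):=T\partial_Tf_V$. For $V=0$ we have $f_0(\zeta)=\im\zeta/\pi$, and $-\sigma_0(1,\tau)$ is \eqref{eq:J}.

Write $G(\zeta,\xi):=\log|(\zeta-\bar\xi)/(\zeta-\xi)|$ for the Green function of $\HH$. Our first result describes the effect of an arbitrary periodic environment.

\begin{thm}\label{thm:green}
Let $V\in\mathcal V_n$. The limit in \eqref{eq:fdef} exists, and there is a positive measure $\mu_V$ on $\HH$ such that
\begin{equation}\label{eq:green}
f_V(\zeta)=\frac{\im\zeta}{\pi}+\frac1{2\pi^2}\int_\HH G(\zeta,\xi)\,\mu_V(\dd\xi).
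\end{equation}
This measure is carried by the compact radial segments
\[
I_{k,\ell}:=\{\zeta:\arg\zeta=\pi\ell/n,\ \rho_V(\zeta)=k\},\qquad k\ge1,\quad 1\le\ell\le n-1,
\]
some of which may be single points. The surface tension is convex, and satisfies $\det D^2\sigma_V=\pi^2$ for $n\tau\notin\Z$. Its subdifferential at $(k,\ell/n)$ has area
\[
m_{k,\ell}(V):=\mu_V(I_{k,\ell}).
\]
\end{thm}

When $m_{k,\ell}(V)>0$, the bead density and the tilt stay locked at $(k,\ell/n)$ while the two conjugate fields range over a convex set of area $m_{k,\ell}(V)$. As in the dimer literature, we call this set a \textbf{smooth phase}.

\subsection{Smooth phases and the inverse problem}
The areas $m_{k,\ell}$ depend on $V$ in a nonlinear way. Nevertheless, the numbers $k\,m_{k,\ell}$ add up exactly as squared Fourier coefficients would.

\begin{thm}[Plancherel formula]\label{thm:planch}
For every $V\in\mathcal V_n$,
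\begin{equation}\label{eq:planch}
\sum_{k\ge1}\sum_{\ell=1}^{n-1}k\,m_{k,\ell}(V)=\frac1\pi\int_\HH\im\xi\,\mu_V(\dd\xi)=\frac{v(V)}2 .
\end{equation}
\end{thm}

Since $G>0$, we immediately obtain the following rigidity statement.

\begin{cor}
Every nonzero $V\in\mathcal V_n$ has a smooth phase, and satisfies $f_V>f_0$ throughout $\HH$.
\end{cor}

Our next result says that finiteness of the sum in \eqref{eq:planch} is the only restriction on the phase diagram, and that the areas are complete invariants of the partition function.

\begin{thm}[Inverse theorem]\label{thm:inverse}
Let $(m_{k,\ell})_{k\ge1,\,1\le\ell\le n-1}$ be nonnegative numbers with $\sum k\,m_{k,\ell}<\infty$. Then the set of $V\in\mathcal V_n$ with $m_{k,\ell}(V)=m_{k,\ell}$ for all $k,\ell$ is nonempty, and compact in $L^2$. All of its elements have the same free energy and the same volumes $\mathrm{Vol}_{k,\ell}(V)$.
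\end{thm}

Conversely, the volumes determine the free energy; see Lemma \ref{lem:kast} and \eqref{eq:fq}. Thus the arrays of weighted bead volumes on $\mathbb{T}_n$ are in bijection with the positive cone of a weighted $\ell^1$ space. The volumes computed in \cite{J} correspond to the apex of this cone.

\subsection{Random environments on $\R\times\Z$}\label{sec:randomintro}
The length of the strings plays no role above. If $V$ has period $L$, then $\tilde V(t):=LV(Lt)$ has period one and variance $L^2v(V)$, and $f_V(\zeta)=L^{-1}f_{\tilde V}(L\zeta)$. Hence \eqref{eq:green} and the second equality in \eqref{eq:planch} hold for all periods. Neither identity mentions the periods, which suggests letting them grow.

An \textbf{ergodic environment} is a measurable stationary random function $V$ on $\R\times\Z$, with mean zero and finite variance $v(V)$, which is ergodic under the shifts in each of the two directions separately. Any mixing field with these moments is an example. Let $V^{(n)}$ be the periodic environment obtained by restricting $V$ to $[0,n)\times\{0,\dots,n-1\}$ and projecting orthogonally onto the functions with zero mean along and across the strings. We will see that the functions $\mathbb E f_{V^{(n)}}$ are precompact for locally uniform convergence on $\HH$. We call any limit point $f_V$ a \textbf{quenched free energy}, and define $\sigma_V$ from it by \eqref{eq:fdef}. We do not address the uniqueness of the limit point, since our results hold for each of them.

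\begin{thm}\label{thm:ergodic}
Every quenched free energy of an ergodic environment $V$ has the form \eqref{eq:green} for a positive measure $\mu_V$ on $\HH$, and
\[
\frac1\pi\int_\HH\im\xi\,\mu_V(\dd\xi)=\frac{v(V)}2 .
\]
\end{thm}

No independence, smallness or exact solvability is assumed here. We close by asking which environment of a given variance is most favourable to a given density and tilt. The answer is a periodic one, even when all ergodic environments are allowed to compete.

\begin{thm}\label{thm:crystal}
Fix $v>0$, $k\ge1$ and $1\le\ell\le n-1$. Let $V^*\in\mathcal V_n$ have $m_{k,\ell}(V^*)=v/2k$ and no other smooth phase. If $V$ is a normalised periodic environment with any periods, or an ergodic environment, and $v(V)\le v$, then
\[
\sigma_V(k,\ell/n)\ge\sigma_{V^*}(k,\ell/n).
\]
Equality holds only if $f_V=f_{V^*}$ on all of $\HH$.
\end{thm}

Such a $V^*$ exists by Theorem \ref{thm:inverse}, and it has variance $v$ by Theorem \ref{thm:planch}. After rescaling time, the result covers every positive density and every rational tilt.

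\subsection{Further discussion of related work}
The bead model on $\R\times\Z$ is due to Boutillier \cite{B}, and the walkers on the ring were studied by Gordenko \cite{Go} and Johnston \cite{J}. A single walker with weight \eqref{eq:weight} is a semi-discrete polymer. If $V$ were white noise, it would be that of O'Connell and Yor \cite{OY}.

The closest earlier results are those for finite fundamental domains. The spectral curve of a periodic dimer model is a Harnack curve \cite{KOS}, and the areas of the holes of its amoeba are coordinates on the space of such curves \cite{KO,O}. We use these theorems as inputs. They give no control on the weights as the number of holes or the size of the domain grows, and supplying that control is the purpose of \eqref{eq:planch} and of its discrete counterpart, Lemma \ref{lem:bound}. The use of a complex coordinate in which the problem becomes harmonic is familiar from Kenyon and Prause \cite{KP}. Lemma \ref{lem:product} is close in spirit to the work of Duits and Kuijlaars \cite{DK} on banded Toeplitz matrices.

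Exact results on dimers with random weights have recently been obtained for special kinds of disorder, for instance in \cite{DVP,MT}. Theorem \ref{thm:ergodic} gives less detailed information, but for general disorder. Theorem \ref{thm:crystal} is a space-time version of the Peierls problem, whose one-dimensional integrable cases were solved by Brazovskii, Dzyaloshinskii and Krichever \cite{BDK}. We discuss the literature on inverse spectral theory in Section \ref{sec:spectral}.

\subsection{Overview}
The rest of the article is organised as follows.
\begin{itemize}
\item In Section \ref{sec:spectral} we interpret our results in terms of periodic differential operators.
\item In Section \ref{sec:kast} we study transfer matrices and prove Theorem \ref{thm:green}.
\item In Section \ref{sec:planch} we prove Theorem \ref{thm:planch}.
\item In Section \ref{sec:inverse} we prove Theorem \ref{thm:inverse}.
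\item In Section \ref{sec:random} we prove Theorems \ref{thm:ergodic} and \ref{thm:crystal}.
\end{itemize}

\section{The bead model and periodic differential operators}\label{sec:spectral}

This section is not needed for the proofs. The Kasteleyn operator of the bead model in the environment $V$ is a first order system, equivalent to the scalar equation
\begin{equation}\label{eq:scalar}
(\partial_t-V_0)(\partial_t-V_1)\cdots(\partial_t-V_{n-1})\psi=z\psi .
\end{equation}
By Lemma \ref{lem:kast}, the volumes $\mathrm{Vol}_{k,\ell}(V)$ are, up to sign, the Taylor coefficients of the equation relating $z$ to the Floquet multipliers of \eqref{eq:scalar}. Theorem \ref{thm:inverse} therefore classifies the Floquet curves of these operators, in every order $n$.

When $n=2$, equation \eqref{eq:scalar} is Hill's equation with potential $V_1'+V_1^2$. The segments $I_{k,1}$ correspond to its spectral gaps, and the areas $m_{k,1}$ are a form of the action variables. In this case our periodic results belong to the theory of Marchenko and Ostrovskii \cite{MO}; see also \cite{Ko,KaP}. Our function $q$ below is modelled on their quasimomentum, and we likewise obtain a trace formula from its expansion at infinity.

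For $n\ge3$ the operator is in general not self-adjoint. McKean \cite{McK} studied the inverse problem for small third order operators, and Krichever \cite{Kr} developed the related theory of the periodic heat operator. We are not aware of an earlier global classification in order $n\ge3$. In our argument, positivity of the bead weights takes the place of self-adjointness. We classify the curves only, and do not parametrise the environments sharing a given curve.

\section{Transfer matrices: Proof of Theorem \ref{thm:green}}\label{sec:kast}

Throughout the proofs we write $\zeta=e^{r+\iota\theta}$, so that $r=\log T$ and $\theta=\pi\tau$.

\subsection{Continuous and discrete transfer matrices}
Define the $n\times n$ matrix $S_z$ by $S_ze_h=e_{h+1}$ for $0\le h\le n-2$ and $S_ze_{n-1}=ze_0$. If $\zeta^n=z\neq0$, then $S_z$ is conjugate to $\zeta S_1$ by a diagonal matrix. We regard $V(t)$ as a diagonal matrix. The \textbf{continuous transfer matrix} of $V\in\mathcal V_n$ is $M(z):=\Psi(1)$, where
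\[
\Psi'(t)=(V(t)+S_z)\Psi(t),\qquad\Psi(0)=I .
\]
If $V\in\mathcal V_n$ equals a constant $NU_j$ on each interval $[\frac{j-1}N,\frac jN)$, its \textbf{discrete transfer matrix} is
\begin{equation}\label{eq:discrete}
M(z):=e^{U_N}(I+S_z/N)\cdots e^{U_1}(I+S_z/N).
\end{equation}
In both cases $M(0)$ is triangular with unit diagonal. We have $\det M(z)=1$ in the continuous case, and $\det M(z)=(1+(-1)^{n-1}z/N^n)^N$ in the discrete case.

\begin{lemma}\label{lem:kast}
For the continuous transfer matrix,
\[
\tr\wedge^\ell M(z)=\sum_{k\ge0}(-1)^{k(\ell-1)}\mathrm{Vol}_{k,\ell}(V)z^k .
\]
For either kind of transfer matrix, if $1\le\ell\le n-1$ and $(-1)^{\ell-1}z>0$, then $\wedge^\ell M(z)$ is nonnegative and primitive.
\end{lemma}

\begin{proof}
Index the standard basis of $\wedge^\ell\C^n$ by subsets $E$ of size $\ell$. The generator of $\wedge^\ell\Psi$ has diagonal entries $\sum_{h\in E}V_h(t)$. Its other nonzero entries correspond to a jump $h\to h+1$ onto an empty site. They equal $1$, except for the jump $n-1\to0$, whose entry is $(-1)^{\ell-1}z$. Expanding in the number of jumps gives the formula. In the discrete case several walkers may jump in one step, but their cyclic order is preserved and the sign rule is the same. In both cases the diagonal entries are positive, and single jumps connect any two subsets.
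\end{proof}

\begin{lemma}\label{lem:cont}
Let $V^N\to V$ weakly in $\mathcal V_n$. Then the continuous transfer matrices of $V^N$ converge to that of $V$, locally uniformly in $z$. The same holds for their discrete transfer matrices, if $V^N$ is a step function with $N$ steps.
\end{lemma}

\begin{proof}
The primitives $B^N(t):=\int_0^tV^N$ converge uniformly to $B(t):=\int_0^tV$, and vanish at $t=1$. The continuous transfer matrix is the time-one solution of $\Phi'=e^{-B}S_ze^{B}\Phi$. The product \eqref{eq:discrete} is the Euler scheme for this equation with $B^N$ in place of $B$. Both claims follow from Gronwall's inequality.
\end{proof}

We now state the results that we borrow from discrete Kasteleyn theory. Consider the hexagonal lattice with an $n\times N$ fundamental domain and positive edge weights. After a gauge transformation, and up to the signs of $z$ and $w$, its spectral curve is
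\begin{equation}\label{eq:curve}
\det\big(wI-(D_N+D_N'S_z)\cdots(D_1+D_1'S_z)\big)=0,
\end{equation}
where $D_j,D_j'$ are arbitrary positive diagonal matrices. The Newton polygon is the triangle with vertices $(0,0),(N,0),(0,n)$. The \textbf{amoeba} of the curve is its image under $(\log|z|,\log|w|)$. The bounded components of the complement of the amoeba are its \textbf{holes}. Each hole is labelled by an interior lattice point of the triangle, namely the gradient there of the Ronkin function, the average of $\log|\det|$ over a torus. A label that does not occur counts as a hole of area zero.

\begin{thm}\label{thm:cited}
The following statements hold.
\begin{enumerate}
\item[(a)] \textup{(\cite{KOS,KO})} The curve \eqref{eq:curve} is a possibly singular Harnack curve. In particular it has at most two points on each torus $\{|z|=a,|w|=b\}$, $a,b>0$.
\item[(b)] \textup{(\cite{KO}, \cite[Section 4]{O})} Among the Harnack curves with the same Newton polygon and boundary points as a given one, the areas of the holes take all nonnegative values, independently of one another.
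\item[(c)] \textup{(\cite{KO,GK,BCT})} Up to the signs of the variables, every Harnack curve is the spectral curve of a positive weighting of any minimal periodic graph with its Newton polygon. In particular, for the triangle above it has the form \eqref{eq:curve}.
\end{enumerate}
\end{thm}

\subsection{The eigenvalues of a transfer matrix}
In this subsection and the next, $M$ is a transfer matrix of either kind. Order its eigenvalues so that $|w_1(z)|\ge\dots\ge|w_n(z)|$, and set $\Lambda_\ell(z):=\log|w_1(z)\cdots w_\ell(z)|$.

The discrete transfer matrix is singular only at $z=(-N)^n$. There $I+S_z/N$ is diagonally conjugate to $I-S_1$, whose adjugate has all entries equal to one. Since $\tr U_j=0$, the adjugate of $M$ has rank one and trace $\prod_j\tr e^{-U_j}$. Therefore
\begin{equation}\label{eq:adj}
\Lambda_{n-1}\big((-N)^n\big)=\sum_{j=1}^N\log\tr e^{-U_j}.
\end{equation}
In particular, in both cases $\Lambda_1,\dots,\Lambda_{n-1}$ are finite and continuous on $\C$.

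\begin{lemma}\label{lem:product}
There are positive measures $\nu_0=0,\nu_1,\dots,\nu_n$ on $(0,\infty)$ such that
\begin{equation}\label{eq:product}
\Lambda_\ell(z)=\int\log\big|1+(-1)^{\ell-1}z/x\big|\,\nu_\ell(\dd x).
\end{equation}
For $\ell<n$ they have no atoms. Together they determine the characteristic polynomial of $M(z)$.
\end{lemma}

\begin{proof}
The case $\ell=n$ follows from the formula for $\det M$, so let $1\le\ell\le n-1$. Suppose first that $M$ is discrete and $z\notin\R$. Two distinct eigenvalues of equal modulus would give, with their conjugates, four points of the curve on one torus. This contradicts Theorem \ref{thm:cited}(a). So $\Lambda_\ell$ is harmonic on $\C\setminus\R$ except at the finitely many points where eigenvalues merge, and by continuity these singularities are removable. Approximating $V$ by step functions and using Lemma \ref{lem:cont}, we see that $\Lambda_\ell$ is harmonic on $\C\setminus\R$ in the continuous case too.

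By Lemma \ref{lem:kast} and the Perron--Frobenius theorem, $\Lambda_\ell$ is also harmonic near the half-line $(-1)^{\ell-1}z>0$. As the logarithm of the spectral radius of $\wedge^\ell M(z)$, it is subharmonic on $\C$. Moreover $\Lambda_\ell(0)=0$ and $\Lambda_\ell(z)\le C(1+|z|^{1/n})$. Hadamard's representation of subharmonic functions of order less than one \cite[Section 4.2]{HK} now gives \eqref{eq:product}. Finiteness of $\Lambda_\ell$ excludes atoms.

The function $\log|w_\ell/w_{\ell+1}|=2\Lambda_\ell-\Lambda_{\ell-1}-\Lambda_{\ell+1}$ is nonnegative and harmonic off $\R$. It is positive near the Perron--Frobenius half-line, and hence on all of $\C\setminus\R$. So $w_1\cdots w_\ell$ is holomorphic on the union of $\C\setminus\R$ with that half-line, and is positive on the half-line. It follows that
\begin{equation}\label{eq:W}
w_1\cdots w_\ell=\exp\int\Log\big(1+(-1)^{\ell-1}z/x\big)\,\nu_\ell(\dd x),\qquad z\notin\R,
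\end{equation}
where $\Log$ is the principal branch. This proves the last claim.
\end{proof}

We now gather all the eigenvalues into a single function on $\HH$. On the sector $\pi(j-1)/n<\theta<\pi j/n$, the point $u:=(-1)^{j-1}\zeta^n$ ranges over $\HH$. There we set
\begin{equation}\label{eq:q}
q(\zeta):=\int\Log(1+u/x)\,\nu_j(\dd x)-\int\Log(1-u/x)\,\nu_{j-1}(\dd x),
\end{equation}
so that $\re q(\zeta)=\log|w_j(\zeta^n)|$. For $1\le\ell\le n-1$ we also set
\[
\gamma_\ell(T):=\log\big|w_\ell/w_{\ell+1}\big|\big((-1)^\ell T^n\big)\ge0,\qquad \kappa_\ell(T):=\nu_\ell\big((0,T^n]\big).
\]

\begin{lemma}\label{lem:q}
The function $\im q$ extends continuously to $\HH$, is nondecreasing in $r$, and equals $\pi\kappa_\ell$ on the ray $\theta=\pi\ell/n$. The function $\re q$ is nonincreasing in $\theta$, and jumps by $-\gamma_\ell$ across that ray. If $\gamma_\ell(T)>0$, then $\kappa_\ell(T)$ is a positive integer.
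\end{lemma}

\begin{proof}
For $u\in\HH$, the imaginary parts of $\Log(1+u)$ and $-\Log(1-u)$ increase with $|u|$, and their real parts decrease with $\arg u$. As $\arg u\to\pi$ the imaginary part of \eqref{eq:q} tends to $\pi\kappa_j$, and as $\arg u\to0$ it tends to $\pi\kappa_{j-1}$. This proves the first two statements.

Suppose $\gamma_\ell(T)>0$. At $z=(-1)^\ell T^n$ the real matrix $\wedge^\ell M(z)$ then has a unique eigenvalue of largest modulus, which must be real. By \eqref{eq:W}, $\kappa_\ell(T)$ is an integer. If it were zero, \eqref{eq:product} would give $\Lambda_\ell(z)\le0\le\Lambda_{\ell\pm1}(z)$, and so $\gamma_\ell(T)\le0$.
\end{proof}

\subsection{The Green potential}
Define
\begin{equation}\label{eq:fq}
f(Te^{\iota\theta}):=\frac1\pi\int_0^\theta\re q(Te^{\iota s})\,\dd s .
\end{equation}
Let $\mu$ be the measure which equals $\gamma_\ell(T)\,\dd T/T$ on the ray $\theta=\pi\ell/n$, for $1\le\ell\le n-1$. Apply Cauchy's theorem to $q(\zeta)\,\dd\zeta/\zeta$ in each sector. Since $\im q$ is continuous across the rays and vanishes for $\theta=0$, we find
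\begin{equation}\label{eq:grad}
\pi\,\partial_rf=\im q,\qquad\pi\,\partial_\theta f=\re q .
\end{equation}
In particular $f$ is convex and $C^1$ in $r$, and concave in $\theta$.

Let $q_0$ and $f_0$ be the corresponding functions for $V=0$. Then $q_0(\zeta)=\zeta$ in the continuous case, and $q_0(\zeta)=N\Log(1+\zeta/N)$ in the discrete case. In both cases $f_0$ is harmonic on $\HH$.

\begin{lemma}\label{lem:free}
In the continuous case the limit \eqref{eq:fdef} exists and equals $f$. It is convex in $V$, and $|f_V-f_W|\le\frac1n\|V-W\|_{L^1}$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\tau pn\rfloor$. Apply Lemma \ref{lem:kast} to the ring with $pn$ strings. The limit in $p'$ is $1/pn$ times the sum of the $\ell$ largest logarithmic moduli of the eigenvalues of its transfer matrix at $(-1)^{\ell-1}T^{pn}$. Decomposing under the shift by $n$ strings, these are the eigenvalues of the matrices $M(z)$ with $z^p=(-1)^{\ell-1}T^{pn}$. As $p\to\infty$, the empirical law of the logarithmic moduli tends to the law of $\re q(Te^{\iota s})$ with $s$ uniform on $[0,\pi]$. Since $\re q$ is nonincreasing in $s$, we obtain \eqref{eq:fq}. The last two claims already hold before the limits are taken.
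\end{proof}

\begin{lemma}\label{lem:pot}
In both cases the function $g:=f-f_0$ is bounded, and
\begin{equation}\label{eq:pot}
g(\zeta)=\frac1{2\pi^2}\int G(\zeta,\xi)\,\mu(\dd\xi).
\end{equation}
For real $x\neq0$,
\begin{equation}\label{eq:poisson}
\re(q-q_0)(x)=\frac1\pi\int\frac{x\,\im\xi}{|x-\xi|^2}\,\mu(\dd\xi).
\end{equation}
\end{lemma}

\begin{proof}
The measure $\nu_n$ does not depend on $V$, so it cancels in $q-q_0$. Hence $g$ is continuous on the closed half-plane. It vanishes on $\R$, because $f(-T)$ is $1/n$ times the average of $\log|\det M|$ over $|z|=T^n$.

In the continuous case $g$ is bounded by Lemma \ref{lem:free}. In the discrete case $(N/\zeta)^NM(\zeta^n)$ is conjugate to a matrix which tends to an invertible limit as $\zeta\to\infty$, so $\re(q-q_0)$ is bounded.

By \eqref{eq:grad} and Lemma \ref{lem:q}, $g$ is harmonic in each sector, and $\partial_\theta g$ jumps by $-\gamma_\ell/\pi$ across the $\ell$th ray. Thus $-\Delta g=\mu/\pi$. A bounded superharmonic function with zero boundary values is the Green potential of its Riesz measure, which gives \eqref{eq:pot}. The rays stay away from $x$, so we may take the normal derivative at $x$ under the integral. This gives \eqref{eq:poisson}.
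\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:green}]
Formula \eqref{eq:green} follows from Lemmas \ref{lem:free} and \ref{lem:pot}. By \eqref{eq:grad} we have $\rho_V=\kappa_\ell$ on the $\ell$th ray. Along every ray from the origin, $\rho_V$ is continuous and nondecreasing and starts from zero. It tends to infinity because $f_V\ge f_0$. So the sets $I_{k,\ell}$ are compact segments, and they carry $\mu_V$ by Lemma \ref{lem:q}.

Since $f_V$ is concave in $\tau$, the function $\sigma_V$ is a supremum of convex functions. Inside a sector, \eqref{eq:q} shows that $f_{rr}>0$. Differentiating the Legendre transform and using harmonicity, we get $\det D^2\sigma_V=-f_{\tau\tau}/f_{rr}=\pi^2$. Finally, the subdifferential of $\sigma_V$ at $(k,\ell/n)$ consists of the pairs $(r,y)$ such that $\partial_rf=k$ and $-y$ lies between the two one-sided $\tau$-derivatives of $f$. Its area is $\int_{\{\kappa_\ell=k\}}\gamma_\ell\,\dd r=\mu_V(I_{k,\ell})$.
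\end{proof}

\section{The Plancherel formula: Proof of Theorem \ref{thm:planch}}\label{sec:planch}

If $g$ is a bounded function of the form \eqref{eq:pot}, for any positive measure $\mu$ on $\HH$, we write
\[
\mathcal E(g):=\frac2\pi\int\im\xi\,\mu(\dd\xi).
\]
This quantity can be read off from the behaviour of $g$ at infinity.

\begin{lemma}\label{lem:moment}
As $T\uparrow\infty$,
\begin{equation}\label{eq:mono}
4T\int_0^\pi g(Te^{\iota\theta})\sin\theta\,\dd\theta\ \uparrow\ \mathcal E(g).
\end{equation}
If $\mathcal E(g)<\infty$ and $\chi\in C_c^\infty(0,\pi)$, then
\begin{equation}\label{eq:chi}
T\int_0^\pi g(Te^{\iota\theta})\chi(\theta)\,\dd\theta\ \to\ \frac{\mathcal E(g)}{2\pi}\int_0^\pi\chi(\theta)\sin\theta\,\dd\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi=\arg\xi$ and $x=\min(|\xi|/T,T/|\xi|)$. Then
\begin{equation}\label{eq:fourier}
G(Te^{\iota\theta},\xi)=2\sum_{j\ge1}\frac{x^j}j\sin j\theta\,\sin j\phi .
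\end{equation}
So the left-hand side of \eqref{eq:mono} equals $\frac2\pi\int\min(1,T^2/|\xi|^2)\im\xi\,\mu(\dd\xi)$. For \eqref{eq:chi}, note that $Tx^j|\sin j\phi|/j\le\im\xi$, and that this quantity tends to zero for $j\ge2$. The sine coefficients of $\chi$ are summable, so dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planch}]
Write $g_V=f_V-f_0$. We first show that $\mathcal E(g_V)=v(V)$.

Suppose that $V$ is smooth. For real $T>0$, the number $q(T)$ is the growth rate of the positive solutions of
\begin{equation}\label{eq:one}
\psi_h'=V_h\psi_h+T\psi_{h-1},\qquad h\in\Z_n .
\end{equation}
Let $c(t):=\frac1{2n}\sum_hV_h(t)^2$. Choose smooth periodic functions $\alpha_h,\beta_h$ with
\[
\alpha_h-\alpha_{h-1}=V_h,\qquad\sum_h\alpha_h=0,\qquad\beta_h-\beta_{h-1}=\tfrac12V_h^2-c-\alpha_h' .
\]
This is possible because the prescribed differences sum to zero over $h$. The positive function
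\[
\psi_h(t)=\exp\Big\{Tt+\frac1T\int_0^tc(s)\,\dd s+\frac{\alpha_h(t)}T+\frac{\beta_h(t)}{T^2}\Big\}
\]
solves \eqref{eq:one} with $V$ replaced by $V+O(T^{-2})$. Solutions of \eqref{eq:one} with positive initial data are monotone in $V$, so
\[
q(T)=T+\frac{v(V)}{2T}+O(T^{-2}).
\]
On the support of $\mu_V$, the ratio $T^2/|T-\xi|^2$ is at most $\sin^{-2}(\pi/n)$ and tends to one. Multiply \eqref{eq:poisson} by $2T$. Fatou's lemma shows that $\mathcal E(g_V)$ is finite, and dominated convergence then gives $\mathcal E(g_V)=v(V)$.

By \eqref{eq:mono} and Lemma \ref{lem:free}, the map $V\mapsto\mathcal E(g_V)$ is a supremum of continuous convex functions on $\mathcal V_n$. It is therefore convex and lower semicontinuous. Since smooth environments are dense, $\mathcal E(g_V)\le v(V)$ for every $V$. A convex function bounded on bounded sets is continuous, so equality holds for every $V$.

It remains to prove the first equality in \eqref{eq:planch}. The segments $I_{k,\ell}$ stay away from the origin, so $\im\xi$ is bounded below on them, and $\mu_V$ is finite. Since $G$ is symmetric and invariant under dilations, the function
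\[
s\mapsto\int g_V(e^s\xi)\,\mu_V(\dd\xi)=\frac1{2\pi^2}\iint G(e^s\xi,\xi')\,\mu_V(\dd\xi)\mu_V(\dd\xi')
\]
is even. We have $\partial_rg_V=\rho_V-\im\zeta/\pi$. By convexity,
\[
0\le\rho_V(\zeta)\le f_V(e\zeta)-f_V(\zeta)\le C(1+\im\zeta).
\]
We may therefore differentiate under the integral at $s=0$, which gives
\[
\int\rho_V\,\dd\mu_V=\frac1\pi\int\im\xi\,\mu_V(\dd\xi).
\]
The left-hand side is $\sum k\,m_{k,\ell}(V)$.
\end{proof}

\section{The inverse problem: Proof of Theorem \ref{thm:inverse}}\label{sec:inverse}

\subsection{Uniqueness and continuity}

\begin{lemma}\label{lem:unique}
If $V,W\in\mathcal V_n$ have the same areas $m_{k,\ell}$, then they have the same free energy and the same volumes.
\end{lemma}

\begin{proof}
Fix $(k,\ell)$, and set $\delta:=\sigma_W(k,\ell/n)-\sigma_V(k,\ell/n)$. On the $\ell$th ray we have $f_V\ge kr-\sigma_V(k,\ell/n)$, with equality on the segment $I_{k,\ell}(V)$. The same holds for $W$. Hence
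\[
f_V-f_W\le\delta\quad\text{on }I_{k,\ell}(V),\qquad f_V-f_W\ge\delta\quad\text{on }I_{k,\ell}(W).
\]
The masses $\mu_V(I_{k,\ell}(V))$ and $\mu_W(I_{k,\ell}(W))$ are equal. Both measures are finite and have bounded potentials, so we may sum over $(k,\ell)$ to get
\[
\frac1{2\pi^2}\iint G\ \dd(\mu_V-\mu_W)\,\dd(\mu_V-\mu_W)=\int(f_V-f_W)\,\dd(\mu_V-\mu_W)\le0 .
\]
The Green kernel is strictly positive definite on differences of measures of finite energy. Thus $\mu_V=\mu_W$ and $f_V=f_W$. By \eqref{eq:fq} the free energy determines $\re q$, and hence each $\Lambda_\ell$ and each $\nu_\ell$. By Lemmas \ref{lem:product} and \ref{lem:kast} it determines the volumes.
\end{proof}

For a discrete transfer matrix we likewise define $m_{k,\ell}:=\int_{\{\kappa_\ell=k\}}\gamma_\ell\,\dd T/T$.

\begin{lemma}\label{lem:mcont}
In either situation of Lemma \ref{lem:cont}, each area $m_{k,\ell}$ converges to $m_{k,\ell}(V)$.
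\end{lemma}

\begin{proof}
The functions $\Lambda_\ell$ and $\gamma_\ell$ converge locally uniformly. Hence the Riesz measures $\nu_\ell$ converge vaguely on $[0,\infty)$. The limit has no atoms, so the functions $\kappa_\ell$ converge locally uniformly. Let $\eta$ be continuous and supported in $[-\frac12,\frac12]$, with $\eta(0)=1$. By Lemma \ref{lem:q},
\[
m_{k,\ell}=\int_0^\infty\eta(\kappa_\ell(T)-k)\,\gamma_\ell(T)\,\frac{\dd T}T .
\]
The limiting $\kappa_\ell$ runs from $0$ to $\infty$, so for large $N$ the integrands are supported in a fixed compact subset of $(0,\infty)$. The claim follows.
\end{proof}

\subsection{Discrete approximations}
In this subsection we fix an array $(m_{k,\ell})$ which vanishes for $k>K$.

\begin{lemma}\label{lem:exist}
If $N>nK$ is coprime to $n$, there is a discrete transfer matrix \eqref{eq:discrete} whose areas are $(m_{k,\ell})$.
\end{lemma}

\begin{proof}
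We first locate the holes of the amoeba of a discrete transfer matrix. By Lemma \ref{lem:q}, on the vertical line $|z|=T^n$ the amoeba omits an interval of length $\gamma_\ell(T)$ between the ranges of $\log|w_{\ell+1}|$ and $\log|w_\ell|$. By Jensen's formula and \eqref{eq:product}, the Ronkin function has gradient $(\kappa_\ell(T),n-\ell)$ there. Since $\log|z|=n\log T$, the hole labelled $(k,n-\ell)$ has area $n\,m_{k,\ell}$. The total mass of $\nu_\ell$ is $\ell N/n$, which is not an integer. So the positive integer values of $\kappa_\ell$ correspond exactly to interior lattice points of the Newton triangle, and these include every $k\le K$.

By Theorem \ref{thm:cited}(b), there is a Harnack curve with hole areas $n\,m_{k,\ell}$ and with the boundary points of the curve $\det(wI-(I+S_z/N)^N)=0$. By Theorem \ref{thm:cited}(c) it has the form \eqref{eq:curve}, up to signs which do not affect the amoeba.

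Each factor $D_j+D_j'S_z$ can be written as $A_j(I+\epsilon_jS_z)A_j'$, with $A_j,A_j'$ positive diagonal and $\epsilon_j>0$. So the product in \eqref{eq:curve} is conjugate to $c\prod_je^{U_j}(I+\epsilon_jS_z)$, where $c>0$ and the $U_j$ are diagonal and traceless. The boundary points on $w=0$ force $\epsilon_j=1/N$. Those on $z=0$ force $c\,e^{\sum U_j}=I$, so that $c=1$ and $\sum_jU_j=0$.
\end{proof}

The key step is a bound on these weights which is uniform in $N$.

\begin{lemma}\label{lem:bound}
The step functions $V^N$ supplied by Lemma \ref{lem:exist} are bounded in $L^2$.
\end{lemma}

\begin{proof}
Constants may depend on $n$ and on the array, but not on $N$. The total mass of $\mu$ is $\sum m_{k,\ell}$, which does not depend on $N$.

We claim that the support of $\mu$ is bounded uniformly in $N$. Fix a ray, and regard $f,f_0,g$ as functions of $r$ along it. By \eqref{eq:fourier}, $\int_\R G(e^{r+\iota\theta},\xi)\,\dd r$ is bounded by an absolute constant. So \eqref{eq:pot} gives some $r_0\in[-1,0]$ with $g(r_0)\le C$. Suppose that the support of $\mu$ meets this ray beyond $r=R>0$. Then $\partial_rf\le K$ on $[r_0,R]$, and hence
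\[
f_0(R)\le f(R)\le f_0(r_0)+C+K(R+1).
\]
As $N\to\infty$, $f_0$ converges locally uniformly to $e^r\sin\theta/\pi$. The inequality therefore fails if $R$ is a large constant and $N$ is large. This proves the claim.

Now evaluate \eqref{eq:poisson} at $x=-N$. On the negative axis, $-\re(q-q_0)$ is the difference between $\Lambda_{n-1}$ and its value for $V=0$. By \eqref{eq:adj},
\[
\sum_{j=1}^N\log\Big(\frac1n\tr e^{-U_j}\Big)=\frac1\pi\int\frac{N\im\xi}{|N+\xi|^2}\,\mu(\dd\xi)\le\frac CN .
\]
On traceless diagonal matrices, $U\mapsto\log(\frac1n\tr e^{-U})$ is convex, and has a nondegenerate minimum equal to zero at $U=0$. It is therefore at least $c\min(|U|^2,|U|)$. For large $N$ it follows that every $|U_j|$ is at most one, and then that
\[
\|V^N\|_{L^2}^2=N\sum_j|U_j|^2\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Suppose first that the array vanishes for $k>K$. By Lemma \ref{lem:bound}, a subsequence of $V^N$ converges weakly in $\mathcal V_n$. The limit has the required areas by Lemma \ref{lem:mcont}.

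For a general array, realise its truncation to $k\le K$ by an environment $V^K$. By Theorem \ref{thm:planch}, $v(V^K)\le2\sum k\,m_{k,\ell}$. Any weak limit point has the required areas, again by Lemma \ref{lem:mcont}.

The set of solutions is weakly sequentially closed, and lies on a sphere by Theorem \ref{thm:planch}. Weak convergence together with convergence of norms implies strong convergence, so this set is compact. The remaining claim is Lemma \ref{lem:unique}.
\end{proof}

\section{Random and optimal environments: Proofs of Theorems \ref{thm:ergodic} and \ref{thm:crystal}}\label{sec:random}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
Let $V$ be an ergodic environment. The functions $\mathbb Ef_{V^{(n)}}$ are precompact. For any limit point $f_V$, the function $g_V:=f_V-f_0$ is a bounded Green potential with $\mathcal E(g_V)\le v(V)$.
\end{lemma}

\begin{proof}
Orthogonal projection decreases norms, so $\mathbb E\,v(V^{(n)})\le v(V)$. Apply the Cauchy--Schwarz inequality to the integral of $V^{(n)}$ over the occupied region, or over its complement. Together with \eqref{eq:green}, this gives
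\begin{equation}\label{eq:CS}
0\le\mathbb Ef_{V^{(n)}}-f_0\le\sqrt{v(V)\min(\tau,1-\tau)} .
\end{equation}
These free energies are locally bounded, convex in $r$ and concave in $\tau$, so they are locally equicontinuous. Any limit $g_V$ is superharmonic and obeys \eqref{eq:CS}, so it is a Green potential. By Theorem \ref{thm:planch}, the left-hand side of \eqref{eq:mono} is at most $v(V)$ for every $n$ and $T$. This bound passes to the limit.
\end{proof}

\subsection{The lower bound}
We must show that no part of the first moment is lost as $n\to\infty$. By \eqref{eq:chi} it is enough to look at small tilts, where the walkers rarely meet.

We use the following facts about the homogeneous model from \cite[Sections 1.5 and 6]{J}; see also \cite{Go}. Consider $\ell$ walkers on $\Z_{n'}$, write $\tau=\ell/n'$, and set
\[
\Delta(E):=\prod_{h<h'\in E}\big|e^{2\pi\iota h/n'}-e^{2\pi\iota h'/n'}\big| .
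\]
The Doob transform of the homogeneous model is the Markov chain $\mathbf P$ in which the walker at $h$ jumps at rate $R_h(E):=T\Delta(E')/\Delta(E)$. Here $E'$ is the state after the jump, and $R_h:=0$ if the jump is impossible. The stationary law is $\Delta(E)^2/(n')^\ell$. It is determinantal with a Hermitian kernel, so two given sites are both occupied with probability at most $\tau^2$. The bead density is
\[
\rho=\mathbf ER_h=\frac{T\sin\pi\tau}{n'\sin(\pi/n')}\ge\frac{T\sin\pi\tau}\pi .
\]

We record two consequences. First, the form of the stationary law gives $\mathbf ER_h^2\le T^2\tau$. Hence $\mathbf E[(R_h-T)^2;h\in X_0]\le2T(T\tau-\rho)\le CT^2\tau^3$, and so
\begin{equation}\label{eq:rate}
\mathbf E\big[|R_h-T|;\,h\in X_0\big]\le CT\tau^2 .
\end{equation}
Second, applying the Cauchy--Schwarz inequality to $\sum_E\Delta(E)\Delta(E')$ gives
\begin{equation}\label{eq:meet}
\mathbf E\big[R_h;\,h'\in X_0\big]\le T\tau^2,\qquad h'\notin\{h,h+1\}.
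\end{equation}

\begin{lemma}\label{lem:lower}
Let $W$ be an ergodic environment which is bounded and Lipschitz in time, with deterministic bounds. Then $\mathcal E(g_W)\ge v(W)$ for every limit point.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Let $\bar W(t)$ be the average of $W_1(t),\dots,W_b(t)$. By the mean ergodic theorem we may choose $b$ so that
\begin{equation}\label{eq:block}
\mathbb E\sum_{h=1}^b(W_h(t)-\bar W(t))^2\ge(1-\varepsilon)\,b\,v(W).
\end{equation}
Let $\Gamma$ be a sum of $b$ independent standard exponential variables. Choose $D$ so that $\mathbb E[\Gamma^2;\Gamma\le D]\ge(1-\varepsilon)b(b+1)$.

\emph{Passages.} Run the stationary chain $\mathbf P$, and consider a block of $b$ consecutive sites. A \textbf{passage} is the time interval $[s,s+d]$ between the entry of a walker into the block and its exit. Passages occur at rate $\rho$. Call a passage \textbf{good} if $d\le D/T$ and it overlaps no other passage through the same block.

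By \eqref{eq:meet}, entries into a nonempty block occur at rate at most $bT\tau^2$. So overlapping passages occur at rate at most $2bT\tau^2$. Now construct the chain by thinning independent Poisson processes, one for each site. At each entry, start a comparison walker which uses the same Poisson processes but jumps at the constant rate $T$. Its passage time has the law of $\Gamma/T$. By \eqref{eq:rate}, passages during which the two walkers separate occur at rate at most $CbT\tau^2$. Since $\rho$ is of order $T\tau$, there is $\tau_0>0$, independent of $T$ and $n'$, such that for $\tau<\tau_0$
\begin{equation}\label{eq:good}
\sum_{\text{good passages}}d^2\quad\text{has mean at least}\quad(1-2\varepsilon)\,\frac{\rho\,b(b+1)}{T^2}\quad\text{per unit time.}
\end{equation}

\emph{The gain from a passage.} Let $Y$ be the integral of the periodic environment over the occupied region, on $n'=pn$ strings and over a long time interval. The Doob transform only changes the weights of the endpoints. Hence $f_{W^{(n)}}-f_0$ is the limit of $\log\mathbf Ee^Y$ per unit area. By the mean ergodic theorem in each direction, the projection in the definition of $W^{(n)}$ changes the environment by $o(1)$ in mean as $n\to\infty$. We may therefore omit it. Then $\mathbf EY$ has mean zero over the environment.

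Divide each period into blocks of $b$ strings, leaving out fewer than $b$ of them. Discard the good passages which contain a time in $n\Z$. Both losses vanish as $n\to\infty$. Let $\mathcal F$ record the whole trajectory except for the $b-1$ internal jump times of each remaining good passage.

The density of a trajectory under $\mathbf P$ depends only on its endpoints and its number of jumps. Whether a passage is good depends only on entry and exit times. Given $\mathcal F$, the good passages are therefore independent, and the $b$ holding times in each are uniform on the simplex with sum $d$. The contribution of a passage $[s,s+d]$ to $Y$ is $O(1/T)$. Up to an error $O(T^{-2})$, it is the sum of its holding times weighted by the $W_h(s)$. Its centred conditional logarithmic moment generating function at one is thus
\begin{equation}\label{eq:gain}
\frac{d^2}{2b(b+1)}\sum_h(W_h(s)-\bar W(s))^2+O(T^{-3}),
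\end{equation}
where the sum and the average $\bar W$ are over the block.

\emph{Conclusion.} By Jensen's inequality, $\log\mathbf Ee^Y\ge\mathbf E\log\mathbf E[e^Y\mid\mathcal F]$. The right-hand side is $\mathbf EY$ plus the expected sum of \eqref{eq:gain} over good passages. Average over the environment, and use \eqref{eq:block} and \eqref{eq:good}. As there is one block for every $b$ strings, we obtain
\[
g_W(Te^{\iota\pi\tau})\ge(1-3\varepsilon)\,\frac{v(W)\sin\pi\tau}{2\pi T}-O(T^{-2}),\qquad0<\tau<\tau_0 .
\]
Apply \eqref{eq:chi} with a nonzero $\chi\ge0$ supported in $(0,\pi\tau_0)$. This gives $\mathcal E(g_W)\ge(1-3\varepsilon)v(W)$, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
By Lemma \ref{lem:upper}, it remains to show that $\mathcal E(g_V)\ge v(V)$. Truncate $V$, mollify it in time and subtract the mean. This produces ergodic environments $W$ as in Lemma \ref{lem:lower} which approximate $V$ in $L^2$. Pass to a further subsequence along which the free energies of $W$ and of $2W-V$ also converge. Convexity gives $2g_W\le g_V+g_{2W-V}$. By \eqref{eq:mono} and Lemmas \ref{lem:upper} and \ref{lem:lower},
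\[
2v(W)\le\mathcal E(g_V)+v(2W-V).
\]
Letting $W\to V$ completes the proof.
\end{proof}

\subsection{Optimal environments}

\begin{proof}[Proof of Theorem \ref{thm:crystal}]
Suppose that $\sigma_V(k,\ell/n)\le\sigma_{V^*}(k,\ell/n)$. It suffices to show that $f_V=f_{V^*}$. Let $I:=I_{k,\ell}(V^*)$. On this segment,
\[
f_V\ge kr-\sigma_V(k,\ell/n)\ge kr-\sigma_{V^*}(k,\ell/n)=f_{V^*}.
\]
The function $u:=g_V-g_{V^*}$ is bounded and continuous, and tends to zero on $\R\setminus\{0\}$. It is superharmonic on the connected set $\HH\setminus I$, because $\mu_{V^*}$ is carried by $I$. By the minimum principle, either $u\equiv0$ or $u>0$ on $\HH\setminus I$.

Suppose the latter holds, and take a Jordan curve in $\HH$ surrounding $I$. For some $c>0$ we have $u\ge c\,g_{V^*}$ on this curve. By the minimum principle, the same inequality holds outside it. So $g_V\ge(1+c)g_{V^*}$ for large $|\zeta|$. By \eqref{eq:mono} and Theorems \ref{thm:planch} and \ref{thm:ergodic},
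\[
v(V)=\mathcal E(g_V)\ge(1+c)\,\mathcal E(g_{V^*})=(1+c)\,v .
\]
This contradicts $v(V)\le v$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} C. Boutillier, \emph{The bead model and limit behaviors of dimer models}, Ann. Probab. 37 (2009).
\bibitem{BCT} C. Boutillier, D. Cimasoni and B. de Tili\`ere, \emph{Minimal bipartite dimers and higher genus Harnack curves}, Probab. Math. Phys. 4 (2023).
\bibitem{BDK} S. A. Brazovskii, I. E. Dzyaloshinskii and I. M. Krichever, \emph{Discrete Peierls models with exact solutions}, Soviet Phys. JETP 56 (1982).
\bibitem{DK} M. Duits and A. B. J. Kuijlaars, \emph{An equilibrium problem for the limiting eigenvalue distribution of banded Toeplitz matrices}, SIAM J. Matrix Anal. Appl. 30 (2008).
\bibitem{DVP} M. Duits and R. Van Peski, \emph{The Gamma-disordered Aztec diamond}, preprint (2025).
\bibitem{GK} A. B. Goncharov and R. Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
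\bibitem{Go} A. Gordenko, \emph{Limit shapes of large skew Young tableaux and a modification of the TASEP process}, preprint (2020).
\bibitem{HK} W. K. Hayman and P. B. Kennedy, \emph{Subharmonic functions, Vol. I}, Academic Press, 1976.
\bibitem{J} S. G. G. Johnston, \emph{Continuous Kasteleyn theory for the bead model}, arXiv preprint (2022).
\bibitem{KaP} T. Kappeler and J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem{KO} R. Kenyon and A. Okounkov, \emph{Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).
\bibitem{KP} R. Kenyon and I. Prause, \emph{Gradient variational problems in $\R^2$}, Duke Math. J. 171 (2022).
\bibitem{Ko} E. Korotyaev, \emph{Characterization of the spectrum of Schr\"odinger operators with periodic distributions}, Int. Math. Res. Not. (2003).
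\bibitem{Kr} I. M. Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys 44 (1989).
\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the spectrum of the Hill operator}, Mat. Sb. 97 (1975).
\bibitem{McK} H. P. McKean, \emph{Boussinesq's equation on the circle}, Comm. Pure Appl. Math. 34 (1981).
\bibitem{MT} Q. Moulard and F. Toninelli, \emph{Dimers with layered disorder}, preprint (2025).
\bibitem{OY} N. O'Connell and M. Yor, \emph{Brownian analogues of Burke's theorem}, Stochastic Process. Appl. 96 (2001).
\bibitem{O} J. A. Olarte, \emph{The moduli space of Harnack curves in toric surfaces}, Forum Math. Sigma 9 (2021); arXiv:1706.02399.
\bibitem{ST} D. Shlyakhtenko and T. Tao, \emph{Fractional free convolution powers}, Indiana Univ. Math. J. 71 (2022).
\end{thebibliography}

\end{document}
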